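\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\rH}{\widetilde{\mathcal H}}
\newcommand{\ot}{\otimes}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}

\title{Integral Khovanov homology distinguishes mutants}
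\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that integral Khovanov homology, reduced or unreduced, is not preserved by Conway mutation of knots. Invariance fails at every odd prime. Hence the complexes of bimodules attached to mutant tangles need not be chain homotopy equivalent. The proof also shows that every finite abelian group of odd order embeds in the Khovanov homology of a knot.
\end{abstract}

\section{Introduction}

In \cite{Kh2} Khovanov extended his link homology $\cH$ of \cite{Kh1} to tangles. A diagram $D$ of an $(m,n)$-tangle gives a complex $\cF(D)$ of bimodules over the arc rings, and his main theorem says that diagrams of isotopic tangles give chain homotopy equivalent complexes. The Kauffman bracket, which $\cF$ categorifies, survives more than isotopy. It is unchanged by \emph{Conway mutation}, in which a ball whose boundary meets the tangle in four points is cut out and reglued after a half-turn. It is natural to ask whether the theorem remains true with mutation in place of isotopy.

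Wehrli \cite{We1} showed that it does not if the mutation redistributes strands among the components of a link. For mutations that preserve components, and so for all mutations of knots, Bar-Natan \cite{BN2} proposed a proof of invariance, but it had gaps. Invariance with coefficients in $\F_2$ was then proved by Wehrli \cite{We2} and by Bloom \cite{Bl}. Recently Kotelskiy, Watson and Zibrowius \cite{KWZ2} proved that mutant knots have the same reduced homology $\rH$ over every field. Additional structure on Khovanov homology can separate mutants \cite{Sa}. For the groups themselves over $\Z$, the ring over which $\cF$ is defined, the question has remained open. We answer it in the negative:

\begin{quote}
\emph{For every odd prime $p$ there are two mutant knots whose reduced Khovanov homologies differ at $p$, and whose unreduced Khovanov homologies differ at $p$.}
\end{quote}

On the way we prove that the homology of knots contains $p$-torsion for every odd prime $p$. This is predicted by the conjectures of \cite{GOR}. Earlier examples concern small primes \cite{BN3,MPSWY,MS}.

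The construction is based on long twist regions. An infinite twist on two strands carries an action of a polynomial ring in one variable $a$. In Section~\ref{sec:modules} we use it to attach a graded module over this ring to each tangle with four endpoints. Multiplication by $a$ gives a sequence of maps between the graded pieces of the module, which we call \emph{arrows}. In Section~\ref{sec:pretzel} we place several twisted tangles side by side, as in a pretzel knot, and express the homology through their arrows $\alpha_i$. The answer involves the ordered product
\[
(1+\alpha_1\eta_1)(1+\alpha_2\eta_2)\cdots(1+\alpha_r\eta_r),
\]
where the $\eta_i$ anticommute. Mutation permutes the factors. Over a field every arrow is a sum of identity maps and zero maps, but over $\Z$ there are others. In Section~\ref{sec:proof} we show that enough of them come from tangles for the order of the factors to matter. This proves that the two knots exist, but does not produce diagrams for them. Section~\ref{sec:cons} returns to tangles and says what remains open.

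Several tools are borrowed. The infinite twist is the projector of Cooper--Krushkal \cite{CK} and Rozansky \cite{Ro1}, and its polynomial action and finite model are due to Hogancamp \cite{Ho}. The passage from long twists to Hochschild homology is Rozansky's \cite{Ro2}; see also \cite{Wi}. The idea of constraining four-ended tangles by matrix factorizations comes from \cite{KWZ2}, and we carry it out with Ballinger's integral version \cite{Ba} of the construction in \cite{KR}. Dots are slid along strands as in \cite{BN2,HN,LS}.

\section{Twist regions and modules over a polynomial ring}\label{sec:modules}

\subsection{Tangles with four endpoints}

Fix an odd prime $p$. Let $R=\Z_p$ be the ring of $p$-adic integers and $\Bbbk=R[t]$. We work in Bar-Natan's category of dotted cobordisms \cite{BN1} for the Frobenius algebra $\Bbbk[X]/(X^2-t)$. Complexes have a homological degree and an internal degree. The word \emph{degree} alone means the latter, and $\{k\}$ raises it by $k$. A dot has degree $2$. We use the same letter for a diagram and its complex, and omit the overall shifts that depend on orientations.

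Number the four endpoints of a tangle clockwise from the top left, and let $X_i$ be the dot at the $i$-th endpoint. Products of tangles are horizontal, and the \emph{closure} of a tangle joins $1$ to $2$ and $4$ to $3$. Let $\one$ be the pair of horizontal arcs, $e$ the pair of vertical arcs, and $S$ either saddle between them. Put
\[
x=X_1-X_2=X_4-X_3,\qquad y=X_1-X_4=X_2-X_3,\qquad z=X_1+X_3 .
\]
The ring $H=\End(\one\oplus e)$ is the version over $\Bbbk$ of the arc ring $H^2$. Explicitly (compare \cite{KWZ1}),
\[
\End(\one)=R[y,z]/(yz),\qquad \End(e)=R[x,z]/(xz),\qquad S^2=z,
\]
and each of the other two morphism spaces is $R[z]S$. A crossing is $\sigma=(e\{1\}\to\one)$ or $\sigma^{-1}=(\one\to e\{-1\})$, with $\one$ in homological degree $0$.

\subsection{The projector}\label{ssec:proj}

Consider the complex
\[
P=\bigl(\cdots\xrightarrow{\,x\,}e\{5\}\xrightarrow{\,z\,}e\{3\}\xrightarrow{\,x\,}e\{1\}\xrightarrow{\,S\,}\one\bigr).
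\]
By \cite{CK,Ro1}, the twist $\sigma^n$ is homotopy equivalent to the subcomplex $P^{\ge -n}$, and $eP\simeq 0\simeq Pe$. Let $a$ be the endomorphism of $P$ of bidegree $(-2,4)$ given by $S:P^0\to P^{-2}$ and by the identity maps $P^{-i}\to P^{-i-2}$ for $i>0$. Then $ay=ya=0$. Computing the cohomology of $\End(P)\simeq\Hom(\one,P)$ from the description of $H$, we find that
\[
E=R[a,y]/(ay)\longrightarrow\End(P)
\]
is a quasi-isomorphism. Multiplication by $P$ is the localization that kills $e$, so $E$ is also the endomorphism algebra of $\one$ in the dg quotient \cite{Dr} by $e$. The two inclusions $P\to PP$ are homotopic homotopy equivalences. Hence $a\ot1\simeq1\ot a$ on $PP$.

The identity maps $P^{-2i+1}\to P^{-2i}$ form a null-homotopy of $x$. The map $S:P^0\to P^{-1}$ and the identity maps $P^{-2i}\to P^{-2i-1}$, $i>0$, form a null-homotopy of $z$. Both commute with $a$. So the four dots on $P$ agree up to sign and $a$-linear homotopy.

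By a \emph{module} we mean a bigraded dg module $L$ over $R[a]$ whose part $L_j$ of degree $j$ is a perfect complex over $R$ and vanishes for $j\ll0$. All tensor products are derived. Put
\[
P(L)=L\ot_{R[a]}P,\qquad \Sigma=P(R)=\Cone(a).
\]
There is a free model for $P$, namely
\begin{equation}\label{eq:free}
R[a]\ot\bigl(\one\{4\}\xrightarrow{\,S\,}e\{3\}\xrightarrow{\,x\,}e\{1\}\xrightarrow{\,S\,}\one\bigr)
\quad\text{with an extra arrow } -a:\one\{4\}\to\one .
\end{equation}
It maps $a$-linearly to $P$ by sending the first term to zero and the other three to the corresponding terms of $P$. Cancelling the extra arrows shows that this map is a homotopy equivalence. Setting $a=0$ in \eqref{eq:free} gives a model for $\Sigma$, which is self-dual up to shift.

\subsection{The module of a tangle}

\begin{prop}\label{prop:module}
For every four-ended tangle diagram $T$ there is a module $L(T)$ such that the cones of $y$ on $TP$ and on $P(L(T))$ are homotopy equivalent. We may take $L(\one)=R[a]$.
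\end{prop}

\begin{proof}
We first deform $H$ and $T$, as is done over fields in \cite{KWZ2}. Let $\one'=(x\,|\,yz)$ and $e'=(y\,|\,xz)$ be the Koszul factorizations of $xyz$ over $R[x,y,z]$. The cohomology of $\End(\one'\oplus e')$ is $H$. Since it is free over $R$, it carries a minimal $A_\infty$ model, in which $\mu_n$ has degree $6-3n$. A morphism in $H$ has odd degree exactly when its source and target differ, so $\mu_n=0$ for odd $n$. Let $U$ have bidegree $(-2,6)$. The operations $U^{k-1}\mu_{2k}$ make $H_U=H[U]$ a bigraded $A_\infty$ deformation of $H$.

We use the following results of \cite[Section 3]{Ba}, which hold over $\Z$.
\begin{itemize}
\item The resolutions of $T$ are assigned factorizations, and the saddle maps assemble them into a one-sided twisted complex.
\item Each of these factorizations is homotopy equivalent to a finite sum of shifts of $\one'$ and $e'$.
\item The factorization of a closed crossingless diagram has as its cohomology the value of our TQFT, and saddles induce the TQFT maps up to sign. Here the edge variables are oriented by a checkerboard colouring.
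\end{itemize}
Transfer the twisted complex to the minimal model. Its differential is $\sum_{i\ge1}d_i$, where $d_i$ has bidegree $(i,3-3i)$. By parity, $d_i=0$ for even $i$. So $\sum_k U^kd_{2k+1}$ defines a twisted complex $T_U$ over $H_U$.

The reduction of $T_U$ modulo $U$ is isomorphic to $T$. Indeed, a complex over $H$ is determined by its two closures with the action of dots and saddles, and these agree with those of $T$ up to the signs of the saddles. The two cubes of resolutions, joined by one of the outer saddles, form a cube in which each face has a nonzero composite. So the signs differ from the standard ones by a cocycle on a cube, and rescaling the vertices removes them. The sign of the other outer saddle is then fixed by $S^2=z$.

Let $E_U$ be the endomorphism algebra of $\one$ in the dg quotient of $H_U$ by $e$. Then $E_U/U\simeq E$. Since $E$ is free over $R$ and lies in even homological degrees, the cohomology of $E_U$ is a free $R[U]$-module lifting $E$. In it $ya=cU$ and $ay=c'U$ for some $c,c'\in R$, and computing $aya$ in two ways gives $c=c'$. The cone of $y$ on $\one'$ is
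\[
(x\,|\,yz)\ot(y\,|\,0)\cong(x\,|\,0)\ot(y\,|\,xz),
\]
which is the cone of $x$ on $e'$. So $y$ becomes invertible in the quotient when $U=1$. As $a$ is nonzero modulo $(p,U-1)$, the constant $c$ is a unit. Thus the cohomology of $E_U$ is $R[a,y]$.

This ring has the resolution $R\langle a,y,w\rangle$ with $dw=ay-ya$, which therefore maps quasi-isomorphically to $E_U$. The composite map to $\End(P)$ is homotopic to the standard action, since the only obstruction lies in odd homological degree. The image of $T_U$ in the quotient is now a perfect dg module $\widetilde L$ over $R[a,y]$, and $TP\simeq\widetilde L\ot_{R[a,y]}P$. Take $L(T)=\widetilde L\ot_{R[a,y]}R[a]$. The cone of $y$ on $\widetilde L$ and the cone of $y$ on $L(T)[y]$ are both quasi-isomorphic to $L(T)$ over $R[a,y]$. Tensoring with $P$ finishes the proof.
\end{proof}

\subsection{Arrows and split Grothendieck groups}

An \emph{arrow} is a map $\alpha:u\to v$ of perfect complexes over $R$, up to quasi-isomorphism. We write $(n)$ for multiplication by $n$ on $R$. Since $R$ is complete, complexes and arrows decompose uniquely into indecomposables. Let $h$ be the shift that raises homological degree by one. Let $\cG$ and $\cA$ be the split Grothendieck groups of complexes and of arrows, tensored over $\Z[h^{\pm1}]$ with $\Q(h)$. The tensor product makes $\cG$ a commutative ring and $\cA$ a $\cG$-algebra. An element of $\cA$ is \emph{split} if it is a $\cG$-linear combination of $(0\to R)$, $(R\to0)$ and $(1)$.

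A graded complex has a class in $\cG((q))$. A module has the class
\[
[L]=\sum_j q^j\,[\,a:h^{-2}L_{j-4}\to L_j\,]\in\cA((q)).
\]
A module is a representation of a linear quiver without relations, so it is determined up to quasi-isomorphism by the sequence of these maps in the derived category of $R$. Limits are taken in the $q$-adic topology.

\subsection{Networks}

A \emph{network} is a link diagram on the sphere in which some four-ended tangles have been replaced by boxes, each with a chosen horizontal direction. It is \emph{connected} if its strands form a connected graph once each box is collapsed to a vertex. Strands are not joined at crossings. Unless we say otherwise, each box is filled with some $P(L)$. Setting $X=0$ at a basepoint gives the \emph{reduced complex} of a network $N$, with class $[N]\in\cG((q))$. If one box is filled with $P$ and \emph{marked}, the reduced complex is a module, and $[N]$ denotes its class in $\cA((q))$.

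At a crossing, the reverse saddle is a homotopy $\chi$ with
\begin{equation}\label{eq:chi}
d\chi+\chi d=X+X',\qquad \chi^2=0,\qquad \chi X=\chi X',
\end{equation}
where $X,X'$ are dots on one strand before and after the crossing. By Section~\ref{ssec:proj}, dots also slide through boxes. So in a connected network all dots agree up to sign and $a$-linear homotopy. It follows that $[N]$ does not depend on the basepoint, and that taking the cone of $y$ at a box multiplies $[N]$ by the unit $1+h^{-1}q^2$. Proposition~\ref{prop:module} now gives the first part of the next lemma.

\begin{lemma}\label{lem:replace}
Replacing a box $P(L(T))$ by $TP$ does not change the class of a network, marked or not, provided the new network is connected. If $T$ has no closed components, the closure of $TP$, with $P$ marked, has class $(1+h^{-3}q^6)[L(T)]$.
\end{lemma}

\begin{proof}
For the second part, replace $TP$ by $TPP$ and then by $P(L(T))P$. The reduced closure of $PP$ has the cohomology of the cone of $y$ on $E$. This is free over $R[a]$ on generators of bidegrees $(0,0)$ and $(-3,6)$, and the two copies of $a$ act in the same way. Splitting by degree modulo $4$, we see that this complex is a sum of two shifts of the diagonal $R[a]$-bimodule.
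\end{proof}

Inverting $a$ turns $P$ into the two-sided complex $\cdots\to e\xrightarrow{x}e\xrightarrow{z}e\to\cdots$. Suppose that all boxes of a network are filled with $P$, and let $D$ be the diagram with $e$ in every box. After inverting every $a$, the reduced complex is that of $D$ tensored with a free $R$-module, with differential
\begin{equation}\label{eq:tate}
d+\textstyle\sum_k X_k\xi_k .
\end{equation}
Here there is one dot $X_k$ for each arc of each copy of $e$. The $\xi_k$ are odd operators on the free module, they anticommute pairwise, and $\xi_k^2=\pm a^{-1}$ for the $a$ of that box.

\subsection{Twisting four strands}

Let $\rho$ be the braid $(\sigma_1\sigma_2\sigma_3)^{-2}$, so that $F=\rho^2$ is a full twist. Up to isotopy, $\rho$ fixes both crossingless matchings of four points. The two resulting shifts agree because $\rho$ is invertible, and we normalize $\rho$ so that they vanish. Then $\cF(\rho)$ is quasi-isomorphic to the bimodule $H_\psi$, for a graded automorphism $\psi$ fixing the idempotents. Sliding dots gives $\psi(X_i)=X_{i+2}$. After an inner automorphism, $\psi$ fixes the saddles, and $\psi(x)=-x$, $\psi(y)=-y$. The isomorphism $\psi(P)\cong P$ that is the identity on $\one$ has signs $+,+,-,-,+,+,\dots$, so
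\begin{equation}\label{eq:psi}
\psi\ \text{ takes } a \text{ to } -a .
\end{equation}

Bimodules over $H$ are $\Bbbk$-symmetric unless we say otherwise, and $\tr$ denotes the Hochschild complex over $\Bbbk$. Suppose that two empty boxes of a network border a common region. Filling them with crossingless matchings in all ways gives a complex of $H$-bimodules $\cK$. We can also join the two boxes by a four-strand braid running through that region.

\begin{lemma}\label{lem:twist}
Join the boxes by $\rho^n$. In any given range of degrees, and for $n$ large, the reduced complex is quasi-isomorphic to $\tr(\cK\ot_H H_{\psi^n})$, compatibly with the actions at the other boxes. The same holds for several pairs of boxes at once.
\end{lemma}

\begin{proof}
This is Rozansky's argument \cite{Ro2}, which we recall to keep track of degrees. The normalized $F$ consists of the identity diagram, shifted by $\{12\}$, and a subcomplex $F'$ of diagrams with at most two through strands. A cup slides through $F^k$, leaving the normalized two-strand twist $\one\{4k\}\to e\{4k-1\}\to\cdots\to e\{1\}$. Now $F^k$ is an iterated cone of the identity, shifted by $\{12k\}$, and of the complexes $F^{k-1-i}F'\{12i\}$.

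So $\rho^n$ has a model without circles in which every diagram with a through strand is shifted by at least $2n-c$, for a constant $c$. The terms with smaller shift form a subcomplex. They give projective bimodules, for which joining the boxes computes $\tr$. The quotient contributes to either side only in degrees that tend to infinity with $n$.
\end{proof}

Let $M$ be the bimodule $\cF$ of four parallel strands with $P$ on the middle two. Its cohomology is $E$, and as a one-sided module it is equivalent to $P$. Let $\epsilon\in H$ be the idempotent of $e$. Every term of $M/H$ is a shift of $H\epsilon\ot_{R[X]}\epsilon H$. Hence, in the derived category of bimodules,
\begin{equation}\label{eq:univ}
\Hom(M,B)=\Hom(H,B)\qquad\text{whenever $\epsilon B$ is acyclic.}
\end{equation}
In particular $M$ is the bimodule underlying the dg quotient of $H$ by $e$. Moreover $M\ot_HM\cong M$, and $f\ot1=1\ot f$ for every endomorphism $f$ of $M$.

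For odd $n$, let $T_n$ be the four-ended tangle obtained from $\rho^n$ by closing the two outer strands. It consists of two arcs that run from left to right.

\begin{prop}\label{prop:sigma}
As $n\to\infty$ through odd numbers, $[L(T_n)]$ converges to $\gamma[R]$, where $\gamma\in\cG[[q]]$ has constant term $1$.
\end{prop}

\begin{proof}
Put the basepoint on an outer strand, and let $\bar H$ be the cone of its dot on $H$. By Lemmas~\ref{lem:replace} and~\ref{lem:twist} it suffices to study $\cL=\tr(M\ot\bar H\ot H_\psi)$. This module vanishes in negative degrees and is $R$ in degree $0$. We must show that $a$ acts on it as zero in the derived category of $R$.

By \eqref{eq:univ}, the conjugate of $M$ by $\psi$ is canonically isomorphic to $M$. Let $a'$ be the endomorphism of $M$ corresponding to the conjugate of $a$. By \eqref{eq:psi}, $a'(1)=-a(1)$ in cohomology. Write $\cL\simeq\tr(M\ot\bar H\ot M\ot H_\psi)$. The actions of $a$ on the two copies of $M$ agree, because $a\ot1\simeq1\ot a$ on $PP$ and the basepoint is on another strand. Going around the trace the other way, $a$ on the second copy agrees with $a'$ on the first. So $a-a'$ acts on $\cL$ as zero.

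We claim that $a-a'=a\upsilon$ for an automorphism $\upsilon$ of $M$. The cone of $a$ on $M$ has cohomology $R[y]$ in homological degree $0$ and $yR[y]$ in homological degree $-3$. By \eqref{eq:univ}, the obstruction to factoring $a-a'$ through $a$ is therefore represented by a $\Bbbk$-linear derivation $\partial:H\to yR[y]$. Such a derivation kills $\epsilon$, so it factors through $H/H\epsilon H=R[y]$, where $y^2=4t$. The bimodule $yR[y]$ is symmetric, so $2y\,\partial y=0$ and $\partial=0$. Thus $\upsilon$ exists. It has bidegree $(0,0)$ and $\upsilon(1)=2$. Since $\End(P)$ is $R$ in that bidegree and $2$ is a unit, $\upsilon$ is invertible. This proves the claim and the proposition.
\end{proof}

\begin{definition}
Let $\cR\subset\cA((q))$ be the closure of the $\cG((q))$-span of the classes $[L(T)]$, over all $T$ without closed components. A network is \emph{admissible} if each box is filled with $\Sigma$ or with $P(L(T))$ for such a $T$, and if the network obtained by replacing each $P(L(T))$ by $TP$ is connected.
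\end{definition}

In particular, $[R[a]]$ and $[R]$ lie in $\cR$, and a connected network filled with copies of $P$ and $\Sigma$ is admissible.

\begin{prop}\label{prop:approx}
Let $N$ be admissible, with $k$ boxes $\Sigma$. If $N$ is unmarked, $\gamma^k[N]$ is a limit of classes of knot diagrams. These are obtained by replacing each $P(L(T))$ by some $T\sigma^l$ and each $\Sigma$ by some $T_n\sigma^l$. If $N$ is marked, then $[N]\in\cR$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:sigma}, replacing a box $\Sigma$ by $P(L(T_n))$ multiplies the class by $\gamma$ in the limit. Apply Lemma~\ref{lem:replace} to get a connected network filled with copies of $P$, and approximate each $P$ by $\sigma^l$. The parities of the exponents can be chosen to give a knot. Indeed, if there are several components, two of them meet at a box, and changing the parity there merges them. If a box is marked, the complement of that box in this knot is a tangle without closed components, and we apply the second part of Lemma~\ref{lem:replace}.
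\end{proof}

\section{Pretzel networks and complexes of arrows}\label{sec:pretzel}

\subsection{Cubical complexes}

Let $O=R[a_1,\dots,a_r]$, and let $\Lambda$ be the exterior algebra over $O$ on anticommuting generators $\eta_1,\dots,\eta_r$ of bidegree $(2,-4)$. Its basis elements $\eta_I$ are indexed by subsets, and superscripts on $\Lambda$ refer to $|I|$. Put
\[
\Gamma=(1+a_1\eta_1)\cdots(1+a_r\eta_r),\qquad
Z_{s,s'}=\bigl(\Lambda^{\le s}\xrightarrow{\ \Gamma\ }\Lambda/\Lambda^{<s'}\bigr).
\]
Grade everything by $\Z^r$, giving $a_i$ the $i$-th basis vector and $\eta_i$ its negative. A finite $\Z^r$-graded complex of free $O$-modules is \emph{cubical} if each generator has the multidegree and the degree of some $\eta_I$. The complexes $Z_{s,s'}$ are cubical.

A cubical complex $Z$ can be evaluated on arrows $\alpha_i:u_i\to v_i$. Replace each generator of type $I$ by
\[
V_I=\bigotimes_{i\in I}v_i\ot\bigotimes_{i\notin I}u_i,
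\]
replace $a_i$ by $\alpha_i$, and take the total complex. This defines a $\cG$-multilinear map $Z:\cA^r\to\cG$. For modules $L_i$, the complex $Z\ot_O(L_1\ot\cdots\ot L_r)$ splits by multidegree, and each summand is $Z$ evaluated on one arrow of each $L_i$. So its class is $Z([L_1],\dots,[L_r])$, up to a fixed monomial. In the same way we can evaluate the first $r-1$ variables and keep a module over $R[a_r]$.

\subsection{The complex of a pretzel network}

Turn \eqref{eq:free} through a right angle. The result is a \emph{column}
\[
C(a)=\bigl(e_+\xrightarrow{\,S\,}\one_+\xrightarrow{\,y\,}\one_-\xrightarrow{\,S\,}e_-\bigr)
\quad\text{with an extra arrow } \pm a:e_+\to e_- .
\]
Its two halves are $\sigma$ and $\sigma^{-1}$. For $j=0,1$, let $W_j$ be the reduced complex of the closure of
\[
\sigma^j\,C(0)\,C(a_r)\cdots C(a_1).
\]
Tensoring it with $L_1\ot\cdots\ot L_r$ gives the reduced complex of a network $N_j(L_1,\dots,L_r)$ whose columns are $\Sigma,P(L_r),\dots,P(L_1)$. This network is admissible if the $L_i$ are modules of tangles without closed components, because every strand can be followed sideways to the column $\Sigma$.

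\begin{prop}\label{prop:pretzel}
Up to an overall shift, $W_j\simeq\bigoplus_{s\ge0}Y_s\{2s\}$ over $O$, where each $Y_s$ is cubical. For $s\le2$, the complex $Y_s$ is a homological shift of $Z_{s,\,r+j-s}$.
\end{prop}

\begin{proof}
Let $\Theta$ be the exterior algebra over $O$ on $\theta_0,\dots,\theta_r$, and let $\xi$ be a polynomial variable. All of these generators have bidegree $(1,-2)$, and in $\Theta[\xi^{\pm1}]$ the variable $\xi$ anticommutes with each $\theta_i$. The monomial $\theta_I$ stands for the state in which the columns in $I$ are at $\one_-$ and all other factors are at $\one_+$. The column $C(0)$ has index $0$, and $a_0=0$. We describe $W_j$ by two submodules of $\Theta[\xi^{\pm1}]$, much as one describes a vector bundle on a cuspidal cubic by gluing data.

\medskip\noindent\emph{Step 1.} Put the basepoint on the upper closing arc. The states without $e$ contribute $\Theta\oplus\Theta X'$ to $W_j$, where $X'$ is the dot on the lower circle. Let $\Omega$ be the contribution of the other states. The arrows $y$ vanish on $\Omega$. On $\Theta$ they give a map to $\Theta X'$, which is multiplication by $\delta=\sum_i\pm\theta_i$.

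Let $A=O[X]/(X^2)$. Delete the arrows $y$ and turn each factor into a complex of $A$-bimodules, replacing $\one$ by $A$, $e$ by $A\ot A$, and the saddles by multiplication and comultiplication. Tensor $O=A/X$ with these complexes in order. We get a complex of right $A$-modules
\[
Q=\Theta\oplus\Omega\oplus\Omega X .
\]
Comparing merges and splits shows that the kernel $Q_0=\Theta\oplus\Omega X$ of $X$ is the complex $W_j/\Theta X'$. So $W_j$ is the fibre of the map
\begin{equation}\label{eq:fibre}
Q_0\to\Theta,\qquad \theta\mapsto\delta\theta,\qquad \omega X\mapsto(d\omega)_\Theta ,
\end{equation}
where the subscript denotes the component in $\Theta$ of the differential of $Q$.

Give $Q[\xi^{\pm1}]$ the differential $\hat d=d+X\xi$, with Koszul signs. The subcomplex generated by $\Omega[\xi^{\pm1}]$ is acyclic and is a complement to $\Theta[\xi^{\pm1}]$. Let $\pi$ be the projection along it. The differential induced on $\Theta[\xi^{\pm1}]$ is zero, since an arrow out of $\Theta$ leads to some $e_-$, and a column never leaves $e_-$. We have
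\[
\pi(\omega X)=\pm(d\omega)_\Theta\,\xi^{-1}+\text{lower powers of }\xi,
\]
with a sign that depends only on homological degree. Put
\[
\Pi_0=\{\theta\pm\delta\theta\,\xi^{-1}:\theta\in\Theta\}+\xi^{-2}\Theta[\xi^{-1}].
\]
We choose the signs, again depending only on homological degree, so that $\pi:Q_0\to\Theta[\xi^{-1}]/\Pi_0$ is isomorphic to \eqref{eq:fibre}. The induced map $Q[\xi]/Q_0\to\Theta[\xi^{\pm1}]/\Theta[\xi^{-1}]$ is onto, and its kernel is the acyclic complex generated by $\Omega[\xi]$. Therefore $W_j$ is the fibre of
\[
\pi:Q[\xi]\longrightarrow\Theta[\xi^{\pm1}]/\Pi_0 .
\]

\medskip\noindent\emph{Step 2.} The complex $Q[\xi]$ computes $\Ext_A(O,Q)$ as a module over $\Ext_A(O,O)=O[\xi]$. Inverting $\xi$ kills bounded complexes of free $A$-modules. In a single factor, deleting $e_+$ gives a subcomplex, and then deleting $e_-$ gives a quotient. So once $\xi$ is inverted, tensoring with the $i$-th column is naturally isomorphic to tensoring with $O\oplus O\theta_i$, and tensoring with $\sigma$ is naturally isomorphic to the identity. The composite of these isomorphisms is $\pi$, because $\pi$ is the obvious projection on the subcomplex of states without $e_+$.

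The complex $O\ot_AC(a_i)$ has free cohomology of rank two. Write $X_+$ for $X$ in its term $e_+$, and $1_-$ for $1$ in its term $e_-$. The $\hat d$-cycles $X_+\pm a_i\theta_i$ and $1_-\pm\theta_i\xi$ identify this complex, in the derived category of $A$, with a sum of two shifts of $O$. Up to sign, their images under $\pi$ are
\[
(1\pm a_i\theta_i\xi)\,\xi^{-1}\qquad\text{and}\qquad \theta_i\xi=(1\pm a_i\theta_i\xi)\,\theta_i\xi .
\]
For $\sigma$ there is one such cycle, with image $\xi^{-1}$.

The factors are free as left $A$-modules, so these identifications can be composed. Thus $Q$ is a sum of shifts of $O$ in the derived category. By naturality, $\pi$ maps the cohomology of $Q[\xi]$ isomorphically onto the $O[\xi]$-span $\Pi_\infty$ of the ordered products of the elements above, one from each factor. Both $\xi^{-1}$ and $\theta_k\xi$ anticommute with $\theta_i\xi$. Moving them to the right gives
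\[
\Pi_\infty=G\cdot\operatorname{span}\{\theta_I\xi^n: n\ge2|I|-r-j-1\},\qquad
G=(1\pm a_r\theta_r\xi)\cdots(1\pm a_1\theta_1\xi),
\]
with signs that do not depend on $I$. As $\Pi_\infty$ is free over $O$, we obtain
\[
W_j\simeq\bigl(\Pi_\infty\to\Theta[\xi^{\pm1}]/\Pi_0\bigr).
\]

\medskip\noindent\emph{Step 3.} Since $a_0=0$, the element $G$ does not involve $\theta_0$. So we may take $\delta$ as a new generator $\theta_0$ without changing $\Pi_\infty$. With $\eta_i=\pm\theta_i\xi$ for $i\ge1$, we have $G=\Gamma^{-1}$. The complex is now $\Z^r$-graded.

Give $\theta_1,\dots,\theta_r$ weight $1$, and give $\theta_0$ and $\xi$ weight $-1$. Both submodules are homogeneous. The part of weight $s-1$ of $\Theta[\xi^{\pm1}]$ is $\Lambda\xi^{1-s}\oplus\theta_0\Lambda\xi^{-s}$. The corresponding summand of $W_j$ is a cubical complex shifted by $\{2s-2\}$. Put $s'=r+j-s$. The terms coming from $\Lambda\xi^{1-s}$ form a subcomplex of this summand. This subcomplex and the quotient are
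\[
G\Lambda^{<s'+3}\to\Lambda/\Lambda^{\le s-3}
\qquad\text{and}\qquad
G\Lambda^{<s'}\to\Lambda/\Lambda^{\le s}.
\]
The second is equivalent to $G\Lambda^{<s'}\oplus\Lambda^{\le s}\to\Lambda$, and hence to $Z_{s,s'}$. In the same way the first is equivalent to $Z_{s-3,s'+3}$. Finally, $Z_{s-3,s'+3}=0$ for $s\le2$, and $Z_{s,s'}=0$ for $s<0$.
\end{proof}

\subsection{Main results}

Write $\cH$ and $\rH$ for unreduced and reduced Khovanov homology over $\Z$.

\begin{theorem}\label{thm:torsion}
For every odd prime $p$ there is a knot $K$ such that $\rH(K)$ has $p$-torsion.
\end{theorem}

\begin{theorem}\label{thm:main}
For every odd prime $p$ there are knots $K$ and $K'$, related by one Conway mutation, such that
\[
\rH(K)\ot\Z_p\not\cong\rH(K')\ot\Z_p
\qquad\text{and}\qquad
\cH(K)\ot\Z_p\not\cong\cH(K')\ot\Z_p
\]
as bigraded modules.
\end{theorem}

Both are proved in the next section.

\section{Proofs of Theorems \ref{thm:torsion} and \ref{thm:main}}\label{sec:proof}

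\subsection{Torsion at every odd prime}

Take $r=p$, and let $W$ be the reduced complex of the closure of $p$ columns $P$ placed side by side. With $e$ in every box we get two circles, one of which carries the basepoint. By \eqref{eq:tate}, inverting all the $a_i$ turns $W$ into the cone of $\xi_1+\dots+\xi_p$ on a free module of finite rank over $O'=R[a_1^{\pm1},\dots,a_p^{\pm1}]$. The square of this operator is
\[
f=\pm a_1^{-1}\pm\dots\pm a_p^{-1}.
\]
So over any field that is an $R$-algebra, the support of $W\ot_OO'$ is the hypersurface $f=0$. We use Lemma~\ref{lem:twist} to make the $p$ terms of $f$ equal.

Replace each column by the following sequence, read from top to bottom: $P$, an empty box, $P$, an empty box, $P$. Let $a_i$ act on the middle $P$. Join the lower empty box of each column to the upper empty box of the next by a braid $\rho^{n_i}$, and fill the two unused boxes with $\one$. This network is connected. Indeed, the copies of $P$ in the top row are joined to each other, and so are those in the bottom row. The middle copies lie on paths that pair off these $2p$ boxes, and some path joins the two rows because $p$ is odd.

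Let the $n_i$ tend to infinity with fixed parities. By Lemma~\ref{lem:twist}, the limit $W_\infty$ is obtained by pairing the $i$-th pair of boxes with $H_{\psi^{n_i}}$. Each of these boxes is next to a copy of $P$, so we may use $M_{\psi^{n_i}}$ instead.

We compare $M$ with a Koszul complex. Over $E\ot_RE$, the Koszul complex of $a\ot1-1\ot a$ and $y\ot1-1\ot y$ is $E\ot_{R[a,y]}E$. As $E$ is a hypersurface in $R[a,y]$, this is the cone of an endomorphism of degree $-6$ of the diagonal bimodule $E$. Regard these complexes as $R$-symmetric $H$-bimodules by means of the dg quotient, and induce them to $\Bbbk$-symmetric bimodules. Then $E\ot_RE$ becomes the bimodule that fills both boxes with $P$. The bimodule $E$ becomes the cone of an endomorphism of degree $-4$ of $M$, since induction is restriction to the hypersurface $t\ot1=1\ot t$.

So the induced Koszul complex arises from $M$ by twice taking the cone of an endomorphism of negative degree. Degrees are bounded below, so such an endomorphism has an acyclic telescope. Hence an exact functor that preserves direct sums kills $M$ if and only if it kills the Koszul complex.

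Over a field, then, $W_\infty\ot_OO'$ is acyclic if and only if the following complex is. Start with $W\ot_OO'$, and for each $i<p$ take the cones of two endomorphisms, which act on its cohomology as $a_i\pm a_{i+1}$ and as zero. At each later stage they act in the same way up to a nilpotent error. By Nakayama's lemma, the support of the result is the set where $f=0$ and all $a_i\pm a_{i+1}=0$.

By \eqref{eq:psi}, changing the parity of $n_i$ changes the sign in $a_i\pm a_{i+1}$. Choose the parities so that $f$ restricts to $\pm p\,a_1^{-1}$. Then $W_\infty\ot_OO'$ is acyclic over $\Q_p$ and is not acyclic over $\F_p$. So the cohomology of $W_\infty$ has torsion in some degree. By Lemma~\ref{lem:twist} and Proposition~\ref{prop:approx}, so does that of a knot. This proves Theorem~\ref{thm:torsion}. \qed

\subsection{Realizable arrows}

Let $\cR_0\subset\cA$ be the $\cG$-module of constant terms of the elements of $\cR\cap\cA[[q]]$. For an arrow $\alpha:u\to v$ put
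\[
\langle\alpha\rangle=[\alpha]-[u\to0],\qquad \rot\alpha=(v\to\Cone\alpha).
\]
We call $\alpha$ \emph{realizable} if $\langle\alpha\rangle\in\cR_0$.

\begin{lemma}\label{lem:lead}
Suppose that an element of $\cR$ has split coefficients in all degrees below $d$, and that its coefficient in degree $d$ is $[\alpha]$ plus a split element. Then $\alpha$ is realizable.
\end{lemma}

\begin{proof}
For every element of $\cR$, the series of sources is $h^{-2}q^4$ times the series of targets. So its lowest coefficient has source zero in $\cG$. The split elements with source zero are spanned over $\cG$ by $(0\to R)$ and $(1)-(R\to0)$. Up to shift, these are the lowest coefficients of $[R[a]]$ and $[R[a]]-[R]$. Subtracting multiples of these two series, we remove the coefficients below degree $d$ one at a time, and then change the coefficient in degree $d$ to $\langle\alpha\rangle$.
\end{proof}

\begin{prop}\label{prop:product}
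If $\alpha_1,\dots,\alpha_{r-1}$ are realizable, so is $\rot(\alpha_1\ot\cdots\ot\alpha_{r-1})$. Hence realizable arrows are closed under $\rot$ and under tensor products.
\end{prop}

\begin{proof}
Consider $N_0(L_1,\dots,L_{r-1},R[a])$, with the $r$-th box marked. By Proposition~\ref{prop:pretzel}, its class is the value on $[L_1],\dots,[L_{r-1}]$ of a continuous $\cG((q))$-multilinear map $\Phi$. By Proposition~\ref{prop:approx}, $\Phi$ maps $\cR^{r-1}$ to $\cR$.

Evaluate $Y_s\{2s\}$ on arrows $\beta_1,\dots,\beta_{r-1}$. The result is free over $R[a_r]$, with generators in degrees $2s-4$ and $2s$. Its arrows into degrees below $2s$ have source zero, and those into degrees above $2s$ are isomorphisms. For $s=0$ we have $Z_{0,r}=\Cone(a_1\cdots a_r)$, whose arrow into degree $0$ is $\rot(\beta_1\ot\cdots\ot\beta_{r-1})$. So, up to a fixed monomial and modulo split elements,
\[
\Phi(\beta_1,\dots,\beta_{r-1})\equiv\rot(\beta_1\ot\cdots\ot\beta_{r-1})+\text{higher powers of }q .
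\]
Apply $\Phi$ to elements of $\cR\cap\cA[[q]]$ with constant terms $\langle\alpha_i\rangle$. A tensor product with a factor $(u\to0)$ has target zero, so its rotation is split. Lemma~\ref{lem:lead} gives the first statement. The second follows because $\rot^3$ is a shift.
\end{proof}

\subsection{A first arrow that is not split}

\begin{prop}\label{prop:seed}
Some nonzero direct sum of shifts of arrows $(p^k)$, $k\ge1$, is realizable.
\end{prop}

\begin{proof}
Call a network \emph{good} if its reduced cohomology over $R$ is torsion-free. Consider connected networks filled with copies of $P$ and $\Sigma$. Suppose that two of them differ in one box and that exactly one is good. Mark the copy of $P$ in that box. We get a module $L$ with $[L]\in\cR$, and the other network computes the cone of $a$ on $L$.

Take the lowest degree in which $L$ or this cone has torsion. The arrows into lower degrees have free source, target and cone, so they are split. For the arrow into this degree, exactly one of the three complexes has torsion. This arrow is realizable by Lemma~\ref{lem:lead}. One of its rotations has free source and target, and a cone with torsion. The Smith normal form of that rotation gives the required arrow.

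So assume that exchanging $P$ and $\Sigma$ in a box never affects goodness. We derive a contradiction.

\emph{Every connected network without crossings and with $\Sigma$ in all boxes is good.} Fill the boxes with twists $\sigma^{\pm l}$. Choose the signs to make the diagram alternating, and the parities to make it a knot. The reduced integral homology of an alternating knot is free \cite{MO}, so these diagrams are good for all lengths of the chosen parities. Now replace the twists by $\Sigma$ one at a time, keeping the other lengths arbitrary. If the next twist is $\sigma^l$, letting $l\to\infty$ shows that the filling $P$ is good, and therefore so is the filling $\Sigma$. If it is $\sigma^{-l}$, argue with the mirror image, which has the dual complex.

\emph{Some such network is not good.} Take a diagram $D$ of a knot given by Theorem~\ref{thm:torsion}. View each crossing as $\sigma$ and insert a column $P$ beside it, so that filling all boxes with $e$ gives back $D$. Invert every $a$. By \eqref{eq:chi}, conjugating the differential \eqref{eq:tate} by $1\pm\xi_k\chi$ moves the dot $X_k$ across a crossing and changes its sign. So all the dots can be moved to the basepoint, where they vanish. The localized complex is therefore a sum of copies of the reduced complex of $D$, and the network is not good. By our assumption, neither is the network with $C(0)\sigma$ in place of each crossing.

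It remains to see that $C(0)\sigma$ is a direct summand of $C(0)C(0)$, up to shift and homotopy. Write $C(0)$ as the cone of the map $b:\sigma\to\sigma^{-1}$ given by $y$. The second Reidemeister move gives a chain map $\kappa:\sigma^{-1}\sigma\to\sigma\sigma^{-1}$ whose component on $\one\one$ is the identity. Since $y$ kills every morphism to or from a diagram without through strands, $\kappa(b\ot1)=1\ot b$ and $(b\ot1)\kappa=1\ot b$. Thus $1\ot b:C(0)\sigma\to C(0)\sigma^{-1}$ is null-homotopic, and its cone $C(0)C(0)$ splits.
\end{proof}

\subsection{Dependence on the order}

Let $r=4$ and put
\[
\Delta(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=Z_{2,3}(\alpha_1,\alpha_2,\alpha_3,\alpha_4)-Z_{2,3}(\alpha_2,\alpha_1,\alpha_3,\alpha_4)\in\cG .
\]
The two complexes have the same terms. The second is obtained from the first by changing the sign of each monomial of $\Gamma$ that contains $\eta_1\eta_2$. Let $\ell:\cG\to\Q(h)$ be the linear map with $\ell(R)=0$ and $\ell(R/p^k)=k$.

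\begin{lemma}\label{lem:order}
Let $n_2=p^{k_2}$ and $n_3=p^{k_3}$, and let $m,m'$ be powers of $p$ with $n_2n_3\mid m\mid m'$. Take
\[
\alpha_1=(R\to R/m),\qquad \alpha_2=(n_2),\qquad \alpha_3=(n_3),\qquad \alpha_4=(R/m'[-1]\to R),
\]
where $\alpha_1=\rot(m)$ and $\alpha_4$ is a shift of $\rot^2(m')$. Then $\ell\Delta(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=h\min(k_2,k_3)$.
\end{lemma}

\begin{proof}
Put $\varepsilon=1$ for the first complex and $\varepsilon=-1$ for the second. Each is the fibre of a map $\bigoplus_{|I|\le2}V_I\to\bigoplus_{|J|\ge3}V_J$. The $V_I$ have cohomology in homological degrees $0$ and $1$. Let $\phi_0,\phi_1$ be the induced maps.

In homological degree $1$, only the $V_I$ with $4\notin I$ contribute, and they contribute finite groups. The only target is $V_{123}$, and $V_{23}$ maps onto it. So $\phi_1$ is onto, and the length of its kernel does not depend on $\varepsilon$.

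In homological degree $0$, the cohomology of $V_I$ is $R/m$ if $1\in I$, is $R$ if $1\notin I$ and $4\in I$, and is zero otherwise. Because $m\mid m'$, the maps $\alpha_1$ and $\alpha_4$ send generators to generators. The torsion of $\ker\phi_0$ lies in the summands with $1\in I$, where $\phi_0$ does not depend on $\varepsilon$.

It remains to compare the cokernels of $\phi_0$. Write $g_J$ for the generators of the target, and $g=g_{1234}$. The generators of the source map as follows.
\[
\begin{array}{c|l}
I&\text{image}\\ \hline
12& n_3g_{123}+g_{124}+n_3g\\
13& -n_2g_{123}+g_{134}-n_2g\\
14& -n_2g_{124}-n_3g_{134}+n_2n_3g\\
24& g_{124}-n_3g_{234}-n_3g\\
34& g_{134}+n_2g_{234}+\varepsilon n_2g\\
1& n_2n_3g_{123}+n_2g_{124}+n_3g_{134}-n_2n_3g\\
4& \varepsilon n_2g_{124}+n_3g_{134}+n_2n_3g_{234}+\varepsilon n_2n_3g
\end{array}
\]
Use the first two rows to eliminate $g_{124}$ and $g_{134}$, and put $w=g_{123}+g_{234}+2g$. The next four rows become
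\[
n_2n_3g=0,\qquad n_3w=0,\qquad n_2\bigl(w+(\varepsilon-1)g\bigr)=0,\qquad n_2n_3g_{123}=0 .
\]
These imply the last row and the relations coming from $m$. So the cokernel is
\[
(R/n_2n_3)^2\oplus R/(n_2,n_3)\ \ \text{ if }\varepsilon=1,\qquad
R/n_2n_3\oplus R/n_2\oplus R/n_3\ \ \text{ if }\varepsilon=-1 .
\]
The lengths differ by $\min(k_2,k_3)$.
\end{proof}

\subsection{End of the proof}

Suppose that $\rH\ot R$ is invariant under mutation of knots. The networks $N_1(L_1,L_2,L_3,L_4)$ and $N_1(L_2,L_1,L_3,L_4)$, where the $L_i$ are modules of tangles without closed components, are approximated by knots as in Proposition~\ref{prop:approx}. Corresponding knots are related by three mutations: turn over the two columns together, and then turn each one back. Mutation of a knot diagram preserves the numbers of positive and negative crossings, so the omitted shifts agree. Hence the two networks have the same class. By Proposition~\ref{prop:pretzel}, multilinearity and continuity, the map
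\[
\sum_{s\ge0}q^{2s}\bigl(Y_s(\alpha_1,\alpha_2,\alpha_3,\alpha_4)-Y_s(\alpha_2,\alpha_1,\alpha_3,\alpha_4)\bigr)
\]
vanishes on $\cR^4$.

The complexes $Z_{0,5}$ and $Z_{1,4}$ have at most one generator in the target. Their signs can be absorbed in the source, so the terms with $s=0,1$ vanish identically. The term with $s=2$ is a monomial times $\Delta$. So $\Delta$ vanishes on $\cR_0^4$. It also vanishes whenever one of its arguments has target zero, since then at most one $V_J$ with $|J|\ge3$ is nonzero. Therefore $\Delta$ vanishes on any four realizable arrows.

Let $\alpha$ be the arrow of Proposition~\ref{prop:seed}, and let $c$ be twice the largest exponent in it. By Proposition~\ref{prop:product}, the arrows
\[
\rot(\alpha^{\ot c}),\qquad\alpha,\qquad\alpha,\qquad\rot^2(\alpha^{\ot c^2})
\]
are realizable. Any choice of one indecomposable summand from each satisfies the hypotheses of Lemma~\ref{lem:order}, up to shifts. So $\ell\Delta$ of these four arrows is a nonempty sum of powers of $h$ with positive coefficients. This is a contradiction.

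Thus some mutant knots $K,K'$ have different reduced homology over $R$. Over $R[X]$, the complex of a trefoil cut open at a point is the sum of a shift of $R[X]$ and a shift of the cone of $X$. So for any knot $J$, connected sum with the trefoil multiplies $[\rH(J)]$ by a unit of $\cG((q))$, and
\[
[\cH(J\#3_1)]=\lambda\,[\cH(J)]+\lambda'(1+h^{-1}q^4)\,[\rH(J)]
\]
for fixed monomials $\lambda,\lambda'$. If $K$ and $K'$ have the same unreduced homology over $R$, then $K\#3_1$ and $K'\#3_1$ differ in both theories. This proves Theorem~\ref{thm:main}. \qed

\section{Consequences}\label{sec:cons}

\subsection{Tangles}

\begin{prop}
For all $m,n\ge0$ there are $(m,n)$-tangles $T,T'$, related by a mutation within one component, such that $\cF(T)$ and $\cF(T')$ are not chain homotopy equivalent, even as complexes of graded abelian groups.
\end{prop}

\begin{proof}
For $m=n=0$ this is Theorem~\ref{thm:main}. Otherwise tie $K$ and $K'$ into an arc of a flat tangle. The two complexes are then those of $K$ and $K'$, tensored with the same nonzero graded free abelian group.
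\end{proof}

\subsection{Torsion}

By \cite{KWZ2}, the knots of Theorem~\ref{thm:main} have the same reduced homology over every field. In each bidegree their reduced groups therefore have the same rank and the same number of cyclic $p$-primary summands. What differs is the orders of the summands. These orders can be arbitrarily large.

\begin{prop}
Every finite abelian group of odd order embeds in $\rH(K)$ and in $\cH(K)$ for some knot $K$.
\end{prop}

\begin{proof}
The tensor powers of the arrow in Proposition~\ref{prop:seed} are realizable, and they contain $(p^k)$ for arbitrarily large $k$. The arrow $(p^k)$ is not a summand of any $R/p^i\ot\beta$, so it is a summand of an arrow of some $L(T)$. The reduced cohomology of the closure of $T\Sigma$ then has a summand $R/p^k$. So does that of an approximating knot, since $\gamma$ is the class of a complex with a summand $R$. Now take connected sums, and add a trefoil to pass to unreduced homology.
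\end{proof}

\subsection{What remains open}

Our argument inverts $2$, so it does not decide whether mutation preserves the $2$-primary torsion. It also does not decide whether mutant knots have the same unreduced homology over fields of characteristic other than $2$. We have no estimate for the number of crossings of the knots in Theorem~\ref{thm:main}.

\end{document}
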